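\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.75cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\mcb}{\mathcal{B}}
\newcommand{\mcd}{\mathcal{D}}
\newcommand{\mce}{\mathcal{E}}
\newcommand{\mcm}{\mathcal{M}}
\newcommand{\mcu}{\mathcal{U}}
\newcommand{\mcy}{\mathcal{Y}}
\newcommand{\ba}{\bm a}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfn}{\mathbf n}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfx}{\mathbf x}
\newcommand{\msb}{\mathsf b}
\newcommand{\vep}{\varepsilon}
\newcommand{\vrh}{\varrho}
\newcommand{\vsi}{\varsigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pp}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
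\DeclareMathOperator{\Conf}{Conf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Finite-energy ancient Yamabe flows]{Classification and Moduli of Finite-Energy\\ Ancient Yamabe Flows on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$, we classify the ancient Yamabe flows in the round conformal class of $\Ss^n$ whose Yamabe quotient is bounded. Neither symmetry nor separation of the bubbles is assumed.
The flows with $k\ge2$ bubbles form a connected manifold of dimension $k(n+2)$, and each is determined by its bubble parameters at one early time.

Backward in time, the bubbles assemble into towers over $m\ge2$ distinct points, and at most one bubble does not concentrate.
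The points are arbitrary, and an explicit quadratic inequality decides which tower heights occur.
We find the leading order of every scale, including logarithmic corrections when the heights satisfy a Pythagorean relation.
A flow is rotationally symmetric, up to a M\"obius transformation, exactly when $m=2$.

The proof combines a cone inequality in $H^{-1}$ with the analysis of a system of repelling particles in hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Ancient solutions, bubbles, and classification}
Ancient solutions of a geometric flow can sometimes be listed completely. For the Ricci flow on $\Ss^2$, the list consists of the shrinking spheres and the King--Rosenau solutions \cite{DHS}. We consider the corresponding problem for the Yamabe flow
\be\label{YF}
\pp_s g(s)=-R_{g(s)}g(s)
\ee
in the conformal class of the unit round metric $g_{\Ss^n}$, where $n\ge3$. The Yamabe quotient
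\[
\mcy(g):=\Vol_g(\Ss^n)^{-\frac{n-2}{n}}\int_{\Ss^n}R_g\,dv_g
\]
does not increase along \eqref{YF}. We say that an ancient flow has \emph{finite energy} if $\mcy(g(s))$ stays bounded as $s\to-\infty$. The nonround Type I flows of \cite{King,DDKS} have infinite energy \cite[Remark 1.5]{CKM2}.

The first nonround flows of finite energy were the rotationally symmetric bubble towers of Daskalopoulos, del Pino, and Sesum \cite{DDS}. Chen, Kim, and Musso \cite{CKM1} constructed flows without rotational symmetry, with one bubble at each vertex of a family of coaxial regular polygons.

In \cite{CKM2}, the same authors proved that every finite-energy flow approaches a sum of $k$ bubbles as $s\to-\infty$. It is round if $k=1$ and of Type II if $k\ge2$. They determined the leading behavior of the bubbles for radial flows, and for flows whose bubble centers remain separated along a sequence of times. They showed that separation is automatic for $k\le3$, and they constructed flows with arbitrary separated concentration points.

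These theorems leave two questions. Without symmetry, what happens when bubbles collide, as they may for $k\ge4$? And how many flows are there? We answer both, for all $n$ and $k$.

\subsection{Main geometric result}
Let $\mcm_k$ be the set of maximal ancient solutions of \eqref{YF} in the round conformal class with
\[
\lim_{s\to-\infty}\mcy(g(s))=k^{2/n}\mcy(g_{\Ss^n}).
\]
Every finite-energy flow belongs to some $\mcm_k$; see \cite{CKM2} or Lemma \ref{lem:res} below. A sequence converges to $g$ in $\mcm_k$ if it converges smoothly on each compact subinterval of the lifetime of $g$. We write $\Conf_k(M)$ for the space of ordered $k$-tuples of distinct points of $M$.

\begin{definition}
A \emph{pattern} consists of distinct points $\xi_1,\dots,\xi_m\in\Ss^n$ with $m\ge2$, integers $k_1\ge\dots\ge k_m\ge1$, and a number $k_0\in\{0,1\}$. Its \emph{size} is $k_0+k_1+\dots+k_m$. It is \emph{admissible} if
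\be\label{adm}
k_1(k_1-1+2k_0)<\sum_{\beta=2}^mk_\beta(k_\beta+1),\qquad\text{or}\qquad m=2\text{ and }k_1=k_2.
\ee
\end{definition}
Here $k_\alpha$ is the height of a tower of bubbles over $\xi_\alpha$, and $k_0$ counts the bubbles that do not concentrate.

\begin{theorem}[Main geometric result]\label{thm:geo}
Let $n\ge3$ and $k\ge2$.
\begin{enumerate}
\item[(i)] The space $\mcm_k$ is homeomorphic to $(\Conf_k(\R^{n+1})\times\R^k)/S_k$, where the symmetric group acts by permutations on both factors. In particular, it is a connected manifold of dimension $k(n+2)$.
\item[(ii)] Every $g\in\mcm_k$ has an admissible pattern of size $k$ such that
\[
\frac{dv_{g(s)}}{\Vol_{g(s)}(\Ss^n)}\rightharpoonup\frac1k\Big(k_0\,\omega_*+\sum_{\alpha=1}^mk_\alpha\delta_{\xi_\alpha}\Big)\quad\text{as }s\to-\infty.
\]
When $k_0=1$, $\omega_*$ is the normalized volume measure of a unit round metric $g_*$ in the conformal class.
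\item[(iii)] Every admissible pattern of size $k$ is the pattern of some $g\in\mcm_k$.
\item[(iv)] The inversion in any round hypersphere containing $\xi_1,\dots,\xi_m$ is an isometry of every $g(s)$. A fixed M\"obius pullback of $g$ is rotationally symmetric if and only if $m=2$.
\item[(v)] As $s\to-\infty$, the metrics $g(s)/(n(n-1)|s|)$ converge in the Gromov--Hausdorff topology to the following union of $k$ unit spheres. For each $\alpha$, take $k_\alpha$ spheres and glue the south pole of each to the north pole of the next. If $k_0=0$, identify the first north poles of these $m$ chains. If $k_0=1$, attach them to $(\Ss^n,g_*)$ at $\xi_1,\dots,\xi_m$.
\end{enumerate}
\end{theorem}

We abbreviate a pattern by $(k_0;k_1,\dots,k_m)$. The admissible patterns of size four are
\[
(0;1,1,1,1),\qquad(1;1,1,1),\qquad(0;2,2),\qquad(0;2,1,1).
\]
The last one is neither separated nor rotationally symmetric. Thus the behaviors found in \cite{CKM2} cease to be exhaustive as soon as $k=4$.

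By (iv), every two-bubble flow is rotationally symmetric up to a M\"obius transformation. This settles the case of two bubbles, which is left undecided in \cite[Theorem 1.1(v)]{CKM1}.

\subsection{Parabolic formulation and analytic classification}
We set $p=\frac{n+2}{n-2}$, $\nu=\frac{n-2}2$, and $L=1-\frac4{n(n-2)}\Delta_{\Ss^n}$. The substitution
\[
g(s)=n(n-1)|s|\,u(\cdot,t)^{p-1}g_{\Ss^n},\qquad t=-\tfrac{n+2}4\log|s|\qquad(s<0)
\]
turns \eqref{YF} into
\be\label{pb}
\pp_tu^p=u^p-Lu,\qquad u>0.
\ee
Integrals over $\Ss^n$ refer to the round probability measure $\omega$. We equip $H=H^1(\Ss^n)$ with the inner product $\la\phi,\chi\ra=\int\phi L\chi$ and its norm $\|\cdot\|$.

Let $\Hh$ be the open unit ball of $\R^{n+1}$ with the hyperbolic metric $(n-2)^2(1-|a|^2)^{-2}|da|^2$, of curvature $-\nu^{-2}$, and let $d$ be its distance. The stationary solutions of \eqref{pb} are the \emph{bubbles}
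\[
U_a(z):=\Big(\frac{1-|a|^2}{|z-a|^2}\Big)^{\nu}=e^{-B_z(a)},\qquad a\in\Hh,\ z\in\Ss^n,
\]
where $B_z$ is the Busemann function of $z$. The bubble of scale $\lambda\in(0,1)$ at $\xi\in\Ss^n$ is $U_{\lambda,\xi}:=U_a$ with $a=\frac{1-\lambda}{1+\lambda}\xi$. Then $\lambda^\nu=e^{-d(0,a)}$.

For $\ba\in\Conf_k(\Hh)$, we write $U_i=U_{a_i}$, $d_{ij}=d(a_i,a_j)$, and
\[
\sigma=\sigma_{\ba}:=\sum_iU_i,\qquad V(\ba):=\sum_{i<j}\frac1{e^{d_{ij}}-1}.
\]
Let $T_{\ba}\subset H$ be spanned by the $U_i$ and their first derivatives in $a_i$. Let $\mcu_\eta$ be the set of smooth $u>0$ with $Lu\ge0$ and $V(\ba)+\|u-\sigma_{\ba}\|<\eta$ for some $\ba$. For small $\eta$, the \emph{parameters} $X=(\ba,\theta)$ of $u\in\mcu_\eta$ are defined up to permutation by
\be\label{dec}
\psi:=L^{-1}u^p=\sum_{i=1}^k(1+\theta_i)U_i+\chi,\qquad\chi\perp T_{\ba};
\ee
see Lemma \ref{lem:par}.

Given a pattern of size $k$, we put $\Lambda:=k_1^2-\sum_{\beta\ge2}k_\beta^2$ and $\Lambda_+:=\max\{\Lambda,0\}$. We define
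\be\label{expo}
y_\alpha:=\begin{cases}
\frac12-\frac{\Lambda_+}{2k}&\text{if }k_0=0,\ \alpha=1,\\[2pt]
\frac12+\frac{\Lambda_+}{2k}&\text{if }k_0=0,\ \alpha\ge2,\\[2pt]
1&\text{if }k_0=1,
\end{cases}
\qquad y_{\alpha j}:=y_\alpha+j-1,\qquad P_{\alpha j}:=\sum_{l=j}^{k_\alpha}y_{\alpha l}
\ee
for $1\le j\le k_\alpha$. We also set $P_\alpha=P_{\alpha1}$, $B_\alpha=B_{\xi_\alpha}$, and $G_{\alpha\beta}=(2/|\xi_\alpha-\xi_\beta|)^{n-2}$ for $\alpha\ne\beta$.

The \emph{balance equations} for positive numbers $b_{\alpha j}$, with $b_\alpha=b_{\alpha1}$, are $b_{\alpha j}=P_{\alpha j}b_{\alpha,j-1}$ for $j\ge2$, together with the following.
\begin{enumerate}
\item[(A)] If $k_0=0$ and $\Lambda<0$: $\ b_\alpha\sum_{\beta\ne\alpha}G_{\alpha\beta}b_\beta=P_\alpha$ for all $\alpha$.
\item[(B)] If $k_0=0$, and $\Lambda>0$ or $m=2$: $\ G_{1\beta}b_1b_\beta=P_\beta$ for $\beta\ge2$.
\item[(C)] If $k_0=0$, $\Lambda=0$, and $m\ge3$: the equations in (B) and $\sum_{2\le\beta<\gamma}G_{\beta\gamma}b_\beta b_\gamma=k/4$.
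\item[(D)] If $k_0=1$: $\ b_\alpha U_{a_*}(\xi_\alpha)=P_\alpha$ for all $\alpha$, where $a_*\in\Hh$ is a critical point of $\mcb:=\sum_\alpha P_\alpha B_\alpha$.
\end{enumerate}
Finally, let $c_n:=\int(2/|z-\xi|)^{n-2}\,d\omega(z)$ for any $\xi\in\Ss^n$, and let $\kappa:=(n+1)c_n/p$.

\begin{theorem}[Main analytic result]\label{thm:an}
Let $n\ge3$ and $k\ge2$.

\smallskip\noindent\textup{\bf(1) Parametrization.}
There are $\eta,\vep>0$ with the following property. For each $X=(\ba,\theta)$ with $V(\ba)+|\theta|^2<\vep$, exactly one solution $u_X$ of \eqref{pb} on $(-\infty,0]$ stays in $\mcu_\eta$ and has parameters $X$ at $t=0$. It depends continuously on $X$ in $C^\infty_{\mathrm{loc}}$. Near $t=-\infty$, the flows in $\mcm_k$ are precisely the time translates of the $u_X$.

\smallskip\noindent\textup{\bf(2) Asymptotics.}
For every flow in $\mcm_k$, there are an admissible pattern of size $k$ and a solution of its balance equations such that
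\be\label{asy}
u(z,t)=(1+o(1))\Big(k_0U_{a_*}(z)+\sum_{\alpha=1}^m\sum_{j=1}^{k_\alpha}U_{\lambda_{\alpha j}(t),\xi_\alpha}(z)\Big)\quad\text{as }t\to-\infty,
\ee
uniformly in $z\in\Ss^n$, where
\[
\lambda_{\alpha j}(t)^{\nu}=b_{\alpha j}\,(\kappa|t|)^{-y_{\alpha j}}(\log|t|)^{\iota_\alpha}.
\]
In case \textup{(C)}, $\iota_1=\frac12$ and $\iota_\beta=-\frac12$ for $\beta\ge2$. In the other cases, all $\iota_\alpha$ vanish.

\smallskip\noindent\textup{\bf(3) Realization.}
The balance equations of an admissible pattern have a one-parameter family of solutions if $m=2$ or in case \textup{(B)}, and exactly one solution otherwise. For each solution, \eqref{asy} holds for some flow in $\mcm_k$.
\end{theorem}

\begin{remark}
We add three comments.
\begin{enumerate}
\item[(i)] If all $k_\alpha=1$ for $\alpha\ge1$, we recover the scales of \cite[Theorem 1.8]{CKM2}. If $m=2$, we recover those of \cite[Theorem 1.6]{CKM2} without assuming symmetry. Those theorems also give polynomial error bounds, which we do not pursue.
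\item[(ii)] The pattern $(0;2,1,1)$ has the exponents $\frac14,\frac54$ over $\xi_1$ and $\frac34$ over $\xi_2$ and $\xi_3$. Logarithms first appear for $(0;2,1,1,1,1)$. The borderline pattern $(1;2,1,1,1)$ does not occur.
\item[(iii)] Uniqueness is expressed through $X$. We do not describe the set of all flows sharing a pattern, and we make no claim about flows of infinite energy.
\end{enumerate}
\end{remark}

\subsection{Proof strategy and relation to previous work}
The argument has three parts.

\medskip\noindent\textbf{(1) A cone inequality.}
In the variable $\psi$, equation \eqref{pb} is a gradient flow in a fixed Hilbert space; this is the $H^{-1}$ structure of Brezis \cite{Br}. We show that differences of solutions satisfy a cone inequality, uniformly over all weakly interacting configurations. This yields uniqueness and the a priori estimates needed for existence.

Such inequalities are classical for inertial manifolds \cite{MS}. They are related to the Merle--Zaag lemma \cite{MZ}, which is used in \cite{CM} to classify ancient flows near a critical point. The decomposition \eqref{dec} and its spectral gap go back to \cite{BC,Ba}; see also \cite{FG}.

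\medskip\noindent\textbf{(2) Particles in hyperbolic space.}
Backward in time, the points $a_i$ repel one another. The leading-order gradient system in $\Hh$ and the decay $V=O(|t|^{-1})$ appear in \cite{CKM2}. That paper also treats the separated case by a rescaled potential and constructs solutions by shooting, and we use both ideas. Related results for the energy-critical heat equation are due to Kim and Merle \cite{KM1,KM2}, under radial symmetry or a noncollision hypothesis.

The new point is the treatment of collisions. Convexity confines the particles to an ideal polyhedron, whose cusps force colliding bubbles to form towers. A monotonicity formula in the spirit of \cite{Hu} then selects the exponents. The point $a_*$ is a conformal barycenter in the sense of \cite{DE}.

\medskip\noindent\textbf{(3) Geometric results.}
These follow from \eqref{asy}. Symmetry is proved by a reflection argument started at $t=-\infty$. Ye \cite{Ye} used reflection for the forward flow.

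\subsection{Organization of the paper}
Section \ref{sec:near} contains the estimates near a sum of bubbles. Sections \ref{sec:par}, \ref{sec:asy}, and \ref{sec:real} prove the three parts of Theorem \ref{thm:an}. Theorem \ref{thm:geo} is proved in Section \ref{sec:geo}. Appendix \ref{app} contains the proofs of four technical lemmas.

\subsection{Notation and conventions}
The constants $c,C>0$ may change from line to line. In Sections \ref{sec:near} and \ref{sec:par} they depend only on $n$ and $k$, unless indicated otherwise, and $o(1)$ tends to zero with $\eta$. Later they may depend on the flow or the pattern.

We write $|\cdot|_q$ for the $L^q$ norm, so that $|\phi|_{p+1}\le\|\phi\|$ and $\|L^{-1}f\|\le|f|_{(p+1)/p}$. The M\"obius group acts on functions by $\phi\mapsto|\Phi'|^\nu\phi\circ\Phi$. This action preserves both norms of $\phi$ and equation \eqref{pb}, and it moves bubbles by isometries of $\Hh$. We let $\bfe_{ij}=\nabla_{a_i}d_{ij}$ be the unit vector at $a_i$ pointing away from $a_j$.

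We use the homotopy invariance of the Brouwer degree in the following form.
\begin{enumerate}
\item[(H)] Let $\Omega$ be relatively open in $[T_0,T_1]\times\R^l$, and let $F:\Omega\to\R^l$ be continuous with $F^{-1}(X_*)$ compact. Then the degree of $F(T,\cdot)$ at $X_*$ is independent of $T$.
\end{enumerate}

\section{Dynamics near a Sum of Bubbles}\label{sec:near}
\subsection{Setup}
We have $LU_a=U_a^p$ and $\|U_a\|=1$. For $\bfe\in T_a\Hh$, the derivative $Z=dU_a(\bfe)$ satisfies
\[
LZ=pU_a^{p-1}Z,\qquad|Z|\le|\bfe|U_a,\qquad\la Z,U_a\ra=0,\qquad\|Z\|^2=\tfrac p{n+1}|\bfe|^2.
\]
It suffices to check this at $a=0$, where $U_a=1$ and $Z$ is a first spherical harmonic. Likewise, all covariant $a$-derivatives of $U_a$ and $LU_a$ are bounded by multiples of $U_a$ and $U_a^p$, respectively. Inner products between derivatives of different bubbles are therefore $O(V)$.

We fix $\delta:=1/n$ and set $\mce:=\sigma^p-\sum_iU_i^p\ge0$. The next two lemmas are standard, and we prove them in Appendix \ref{app}.

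\begin{lemma}[Interaction estimates]\label{lem:int}
We have $|\nabla V|\ge cV$ on $\Conf_k(\Hh)$. If $V\le1$ and $|\bfe|=1$, then $|\nabla V|\le CV$ and
\begin{gather}
|\mce|_{(p+1)/p}^2+\int\big|\mce-pU_i^{p-1}(\sigma-U_i)\big|U_i\le CV^{1+\delta},\label{int1}\\
\sum_{j\ne i}\la U_j,dU_i(\bfe)\ra=c_n\nabla_iV\cdot\bfe+O(V^{1+\delta}).\label{int2}
\end{gather}
As $V\to0$, uniformly for $\chi\perp T_{\ba}$,
\be\label{gap}
p\int\sigma^{p-1}\chi^2\le\Big(\frac n{n+4}+o(1)\Big)\|\chi\|^2.
\ee
\end{lemma}

\begin{lemma}[Bubble parameters]\label{lem:par}
For small $\eta$, each $u\in\mcu_\eta$ has a decomposition \eqref{dec} with $V+|\theta|+\|\chi\|+\|u-\sigma\|=o(1)$. Up to permutation, it is the only one with $V+|\theta|+\|\chi\|$ below a fixed constant, and it depends smoothly on $\psi\in H$. If $\tilde X$ has small $V(\tilde\ba)$ and $\tilde\theta$, then after relabeling
\[
\dist(X,\tilde X)\le C\Big\|\psi-\sum_i(1+\tilde\theta_i)U_{\tilde a_i}\Big\|
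\]
whenever the right-hand side is small.
\end{lemma}

From now on, $\ba$ and $\theta$ are the parameters of $u$. We let $\Pi$ be the orthogonal projection onto $T_{\ba}$, and we set $\Pi^\perp=1-\Pi$ and
\[
\rho:=u-\sigma,\qquad\mcd:=\|u-\psi\|,\qquad Q:=\|\rho\|^2+V^{1+\delta}.
\]
Equation \eqref{pb} reads $\psi_t=\psi-u$, so $\mcd=\|\psi_t\|$ along solutions.

The condition $Lu\ge0$ says that the scalar curvature is nonnegative. Since $\pp_sR=(n-1)\Delta_gR+R^2$, it is preserved by the flow and holds for every ancient flow. The Green function of $L$ is bounded below, so $Lu\ge0$ gives $u\ge c\la u,1\ra$. By M\"obius invariance, $u\ge c\la u,U_i\ra U_i$ for each $i$. Hence
\be\label{low}
u\ge c\sigma\quad\text{for }u\in\mcu_\eta.
\ee

\subsection{The modulation equations}
\begin{lemma}\label{lem:mod}
Let $\eta$ be small. For $u\in\mcu_\eta$,
\be\label{static}
|\theta|^2+\|\chi\|^2+\mcd^2\le CQ,\qquad Q\le C(\mcd^2+V^{1+\delta}).
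\ee
Along a solution of \eqref{pb} in $\mcu_\eta$, we have $|\dot X|\le C\mcd$, $\|\Pi\psi_t\|\le C(V+|\theta|+Q)$, and
\be\label{mod}
\dot\ba=\kappa\nabla V+O(Q),\qquad\dot\theta=\tfrac{p-1}p\,\theta+O(V+Q).
\ee
\end{lemma}
\begin{proof}
\textbf{Step 1: The static bounds.}
Let $A\phi=L^{-1}(p\sigma^{p-1}\phi)$, a bounded self-adjoint operator on $H$, and let $\Theta=\sum\theta_iU_i$. By Taylor's formula and \eqref{int1},
\[
\Theta+\chi=\psi-\sigma=L^{-1}(u^p-\sigma^p+\mce)=A\rho+O\big(\|\rho\|^{\min\{2,p\}}+V^{\frac{1+\delta}2}\big).
\]
Since $\Theta\perp\chi$, this gives the first bound in \eqref{static}. Since $\rho=\Theta+\chi+O(\mcd)$, it also gives
\[
\|(1-A)(\Theta+\chi)\|\le o(1)\|\rho\|+C\big(\mcd+V^{\frac{1+\delta}2}\big).
\]
As in \cite{CKM2}, we pair with $\chi-\Theta$, so that the mixed terms cancel. By \eqref{gap} and $\la A\Theta,\Theta\ra=(p+o(1))|\theta|^2$, the pairing is at least $c(\|\chi\|^2+|\theta|^2)$. The second bound follows.

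\smallskip\noindent\textbf{Step 2: The projections.}
We write $u^p-\sum_jU_j^p-pU_i^{p-1}(u-U_i)$ as
\[
\big[u^p-\sigma^p-p\sigma^{p-1}\rho\big]+p(\sigma^{p-1}-U_i^{p-1})\rho+\big[\mce-pU_i^{p-1}(\sigma-U_i)\big].
\]
After multiplication by $U_i$, the first term is at most $C(\sigma^{p-1}\rho^2+|\rho|^{p+1})$ in absolute value. The second is at most $p\mce|\rho|$, because $\sum_i(\sigma^{p-1}-U_i^{p-1})U_i=\mce$. By \eqref{int1}, the integral of the whole expression against any function bounded by $U_i$ is $O(Q)$.

Testing with $Z=dU_i(\bfe)$, $|\bfe|=1$, and with $U_i$, we obtain
\[
\la\psi-u,Z\ra=\la\sigma,Z\ra+O(Q),\qquad\la\psi-\sigma,U_i\ra=p\la u-U_i,U_i\ra+O(Q).
\]
Now use \eqref{int2} and $\la\psi-\sigma,U_i\ra=\theta_i+O(V)$ to get
\be\label{proj}
\la\psi_t,Z\ra=c_n\nabla_iV\cdot\bfe+O(Q),\qquad\la\psi_t,U_i\ra=\tfrac{p-1}p\theta_i+O(V+Q).
\ee
This bounds $\Pi\psi_t$.

Finally, we differentiate \eqref{dec} and its orthogonality conditions. Since $V+|\theta|+\|\chi\|\le CQ^{1/2}$, we find
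\[
\la\psi_t,Z\ra=\tfrac p{n+1}\dot a_i\cdot\bfe+O(Q^{1/2}|\dot X|),\qquad\la\psi_t,U_i\ra=\dot\theta_i+O(Q^{1/2}|\dot X|).
\]
Thus $|\dot X|\le C\mcd\le CQ^{1/2}$, and \eqref{proj} gives \eqref{mod}.
\end{proof}

In particular, a solution cannot break down while it stays in $\mcu_\eta$. On a bounded time interval, $u$ is bounded above by the maximum principle. It is bounded below by \eqref{low}, since $\ba$ has bounded speed. Hence \eqref{pb} remains uniformly parabolic.

\subsection{The cone inequality}
\begin{lemma}\label{lem:cone}
Let $\eta$ be small, and let $u$ solve \eqref{pb} in $\mcu_\eta$. Let $\zeta=\psi_t$, or let $\zeta=\tilde\psi-\psi$, where $\tilde u$ is another solution with $\|\tilde u-u\|\le\eta$. Then $\Gamma:=\|\Pi^\perp\zeta\|^2-\|\Pi\zeta\|^2$ satisfies
\be\label{cone}
\dot\Gamma\le-\tfrac4n\Gamma-\tfrac2n\|\zeta\|^2.
\ee
\end{lemma}
\begin{proof}
We have $\zeta_t=\zeta-\msb^{-1}L\zeta$ with
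\[
\msb=p\int_0^1\big(u+r(\tilde u-u)\big)^{p-1}dr,
\]
where $\tilde u=u$ in the first case. Here $|\msb-p\sigma^{p-1}|_{n/2}=o(1)$, and $\msb\ge u^{p-1}\ge c\sigma^{p-1}$ by \eqref{low}. Put $q(\phi)=\int\msb^{-1}(L\phi)^2$. The mixed terms of $q$ cancel, and $\|\dot\Pi\|\le C|\dot\ba|=o(1)$. Therefore
\[
\tfrac12\dot\Gamma=\Gamma-q(\Pi^\perp\zeta)+q(\Pi\zeta)+o(1)\|\zeta\|^2.
\]

For $\phi\perp T_{\ba}$, the Cauchy--Schwarz inequality gives $\|\phi\|^4\le q(\phi)\int\msb\phi^2$. By \eqref{gap}, it follows that $q(\phi)\ge(1+\frac4n-o(1))\|\phi\|^2$.

Next let $\phi=\sum(\beta_iU_i+Z_i)\in T_{\ba}$ have norm one, with $Z_i$ a derivative of $U_i$. Then $L\phi=\sum U_i^{p-1}(\beta_iU_i+pZ_i)$, and the $i$-th term is $O(U_i^p)$. Replacing $\msb$ by $p\sigma^{p-1}$ changes $q(\phi)$ by at most $C\int|\msb-p\sigma^{p-1}|\sigma^2=o(1)$. The terms with $i\ne j$ then contribute $O(V)$. Using $\sigma\ge U_i$ in the others, we get
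\[
q(\phi)\le\frac1p\sum_i\int U_i^{p-1}(\beta_iU_i+pZ_i)^2+o(1)=\sum_i\Big(\frac{\beta_i^2}p+\|Z_i\|^2\Big)+o(1)\le1+o(1).
\]
Hence $\dot\Gamma\le-\frac8n\|\Pi^\perp\zeta\|^2+o(1)\|\zeta\|^2$. Since $2\|\Pi^\perp\zeta\|^2=\Gamma+\|\zeta\|^2$, this proves \eqref{cone}.
\end{proof}

\begin{lemma}[A monotone quantity]\label{lem:mono}
There is $\mu\in(0,1]$ such that the following holds for $N:=V+\mu|\theta|^2$ and small $\eta$. Let $u$ solve \eqref{pb} in $\mcu_\eta$ on $[t_0,t_1]$, and set $E(t)=e^{-4(t-t_0)/n}\mcd(t_0)^2$. Then
\be\label{mono}
Q\le C(V^{1+\delta}+|\theta|^2+E),\qquad\dot N\ge c(V^2+|\theta|^2)-CE^2.
\ee
If $u$ stays in $\mcu_\eta$ on $(-\infty,t_1]$, then \eqref{mono} holds with $E=0$. In that case $Q\le CN$ and $\dot N\ge cN^2$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:cone} with $\zeta=\psi_t$ gives $\Gamma\le E$. Hence
\[
\mcd^2=\Gamma+2\|\Pi\psi_t\|^2\le E+C(V^2+|\theta|^2+Q^2).
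\]
Inserting this into \eqref{static} and absorbing $Q^2$ proves the first inequality. By \eqref{mod} and $|\nabla V|\ge cV$,
\[
\dot N\ge cV^2+2\mu\tfrac{p-1}p|\theta|^2-C\mu|\theta|V-C(V+|\theta|)Q.
\]
For small $\mu$, the first two terms absorb the third. The last term is controlled by the first inequality in \eqref{mono} and Young's inequality. For an ancient solution, let $t_0\to-\infty$.
\end{proof}

\subsection{Pointwise control and resolution into bubbles}
The next lemma is proved in Appendix \ref{app} by De Giorgi's iteration.

\begin{lemma}[Pointwise comparison]\label{lem:pt}
If $u$ solves \eqref{pb} in $\mcu_\eta$ on $[t_0-1,t_0]$, then
\[
\sup_{\Ss^n}|u(t_0)/\sigma_{\ba(t_0)}-1|=o(1).
\]
\end{lemma}

Let $J:=\frac p{p+1}\int u^{p+1}-\frac12\|\psi\|^2$. Along any solution,
\[
\dot J=-\mcd^2,\qquad\tfrac12\tfrac d{dt}\mcd^2=\mcd^2-p\int u^{p-1}u_t^2\le\mcd^2.
\]
Consequently,
\be\label{energy}
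\mcd(t)^2\le e^2\big(J(t-1)-J(t)\big).
\ee
The following statement is essentially \cite[Theorem 1.3]{CKM2}. We recall its short proof.

\begin{lemma}[Resolution]\label{lem:res}
A finite-energy ancient flow belongs to $\mcm_k$ for some integer $k\ge1$. Moreover, $J\to k/n$ as $t\to-\infty$, and for each $\eta>0$ we have $u(t)\in\mcu_\eta$ for all sufficiently negative $t$.
\end{lemma}
\begin{proof}
Define the real number $k\ge1$ by $\mcy(g(s))\to k^{2/n}\mcy(g_{\Ss^n})$. We have
\[
\tfrac d{ds}\Vol_g(\Ss^n)^{2/n}=-\mcy(g),\qquad\mcy(g)=\mcy(g_{\Ss^n})\|u\|^2/|u|_{p+1}^2.
\]
It follows that $\int u^{p+1}\to k$ and $\|u\|^2\to k$. Thus $J$ is bounded, and $\mcd\to0$ by \eqref{energy}.

Struwe's theorem \cite{St,BC} states that a bounded sequence of nonnegative functions in $H$ with $\mcd\to0$ has a subsequence of the form $\sigma_{\ba}+o(1)$ in $H$, with a fixed number of bubbles and $V(\ba)\to0$. That number must be $k$. We apply this along every sequence of times tending to $-\infty$.
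\end{proof}

\section{Proof of Theorem \ref{thm:an}: Parametrization}\label{sec:par}
We fix $\eta$ so that the lemmas of Section \ref{sec:near} apply and the error in Lemma \ref{lem:pt} is at most $\frac12$. We prove part (1) for all $X$ with $N(X)<\vep$, where $\vep$ is small. This suffices since $\mu\le1$.

\subsection{Uniqueness}
Let $u$ and $\tilde u$ stay in $\mcu_\eta$ on $(-\infty,0]$ and have the same parameters at $t=0$, with $N<\vep$. By Lemma \ref{lem:mono}, both have $Q\le C\vep$ at all times. Hence $\zeta=\tilde\psi-\psi$ and $\tilde u-u$ both equal $\sigma_{\tilde\ba}-\sigma_{\ba}+O(\sqrt\vep)$ in $H$.

Choose $\eta'\ll\eta$, and then $\vep$ with $\sqrt\vep\ll\eta'$. Let $I$ be the maximal interval ending at $0$ on which $\dist(\ba,\tilde\ba)\le\eta'$. Lemma \ref{lem:cone} applies on $I$. Also $\Gamma(0)\ge0$, because $\zeta(0)\perp T_{\ba(0)}$. Therefore
\be\label{uniq}
e^{4t/n}\Gamma(t)\ge\frac2n\int_t^0e^{4r/n}\|\zeta(r)\|^2\,dr\ge0\quad\text{for }t\in I.
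\ee
At a finite left endpoint of $I$, Taylor expansion of $\sigma_{\tilde\ba}$ would give
\[
\|\Pi\zeta\|\ge c\eta'-C(\eta'^2+\sqrt\vep),\qquad\|\Pi^\perp\zeta\|\le C(\eta'^2+\sqrt\vep).
\]
Then $\Gamma<0$, contrary to \eqref{uniq}. So $I=(-\infty,0]$. Since $\Gamma$ is bounded, letting $t\to-\infty$ in \eqref{uniq} gives $\zeta\equiv0$.

\subsection{Existence}
Fix $X_*$ with $N(X_*)<\vep$. For $X$ with $N(X)<4\vep$, we solve \eqref{pb} forward from
\[
u(0)=\sum_i(1+\theta_i)^{1/p}U_{a_i}.
\]
This function satisfies $Lu(0)\ge0$. The bound for $\mce$ in \eqref{int1} also holds with these coefficients, by the same proof. By Lemma \ref{lem:par}, the parameters $\hat X$ of $u(0)$ therefore lie within $CV(\ba)^{(1+\delta)/2}$ of $X$. Hence $\mcd(0)^2\le CN(X)$, and $N\ge\frac34N(X)$ on the geodesic segment from $X$ to $\hat X$.

For $T\in[-1,0]$, let $F(T,X)$ run along this segment. For $T\ge0$, let $F(T,X)$ be the parameters of $u(T)$, labeled by continuity, provided that $u$ stays in $\mcu_\eta$ on $[0,T]$. Then $F$ is continuous on a relatively open set, and $F(-1,\cdot)$ is the identity.

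Suppose that $F(T,X)=X_*$. If $T\le0$, then $N(X)\le2\vep$. If $T>0$, then \eqref{mono} gives
\[
N(t)\le N(T)+C\mcd(0)^4\le\vep+C\vep^2\quad\text{on }[0,T].
\]
So again $N(X)\le2\vep$, and $u$ stays in $\mcu_{C\sqrt\vep}$. Moreover, $\dist(X,X_*)\le C(T+2)$. By continuous dependence and the observation after Lemma \ref{lem:mod}, the set $F^{-1}(X_*)\cap\{T\le T_1\}$ is compact for each $T_1$. By (H), the equation $F(T,X)=X_*$ is solvable for every $T$.

We translate these solutions to $[-T,0]$. On each compact time interval, their parameters are bounded, and $\sigma/2\le u\le2\sigma$ by Lemma \ref{lem:pt}. The Krylov--Safonov and Schauder estimates give a smooth subsequential limit as $T\to\infty$. This limit is the required solution $u_{X_*}$.

The same compactness, combined with uniqueness, proves continuity in $X$. Along $u_X$ we have $\dot N\ge cN^2$, so $N$ and $Q$ tend to zero as $t\to-\infty$. Thus $u_X$ defines a flow in $\mcm_k$. Conversely, by Lemma \ref{lem:res} and uniqueness, each flow in $\mcm_k$ is a translate of some $u_X$ near $t=-\infty$. \qed

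\section{Proof of Theorem \ref{thm:an}: Asymptotics}\label{sec:asy}
\subsection{The particle system}
Let $u$ stay in $\mcu_\eta$ on $(-\infty,t_0]$, with $t_0<0$ and $N(t_0)\le C_0/|t_0|$. Integrating \eqref{mono} gives $N\le C/|t|$ and $\int_{-\infty}^t|\theta|^2\le CN(t)$. Hence $\int_{-\infty}^tQ\le C|t|^{-\delta}$.

We use the backward logarithmic time $\tau=\log(\kappa|t|)$, and a prime denotes $d/d\tau$. Then \eqref{mod} becomes
\be\label{ode}
\begin{gathered}
a_i'=F_i+r_i,\qquad F_i:=\sum_{j\ne i}f_{ij}\bfe_{ij},\\
f_{ij}:=e^{\tau-d_{ij}}\le C,\qquad\int_\tau^\infty|r|\le Ce^{-\delta\tau},
\end{gathered}
\ee
where $C$ depends only on $n$, $k$, and $C_0$.

\begin{lemma}[Convexity]\label{lem:hull}
For each $\xi\in\Ss^n$, we have $\big(\sum_iB_\xi(a_i)\big)'\ge-C|r|$. If $K\subset\Hh$ is closed and convex and contains all $a_i(\tau_1)$, then $\dist(a_i(\tau),K)\le Ce^{-\delta\tau}$ for all $i$ and $\tau\le\tau_1$.
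\end{lemma}
\begin{proof}
For a convex function $\Phi$, we have $\nabla\Phi(a_i)\cdot\bfe_{ij}\ge(\Phi(a_i)-\Phi(a_j))/d_{ij}$. Taking $\Phi=B_\xi$ and adding the contributions of $(i,j)$ and $(j,i)$ proves the first claim.

Now take $\Phi=\dist(\cdot,K)$, which is convex, and is $C^1$ outside $K$. If $\max_j\Phi(a_j)>0$ is attained at $i$, then $\nabla\Phi(a_i)\cdot F_i\ge0$. Hence $(\max_j\Phi(a_j))'\ge-|r|$ almost everywhere, and we integrate from $\tau$ to $\tau_1$.
\end{proof}

Let $\vrh=d(0,\cdot)$ and $\bfn=\nabla\vrh$, with $\bfn(0)$ any unit vector. Let $\ell_\alpha$ be the geodesic ray from $0$ to $\xi_\alpha$. Convex hulls of points of $\overline\Hh$ are taken in the Klein model. The following elementary lemma is proved in Appendix \ref{app}.

\begin{lemma}[Geometry near finitely many rays]\label{lem:ray}
Fix distinct points $\xi_\alpha\in\Ss^n$.
\begin{enumerate}
\item[(a)] Let $K$ be the convex hull of the $\xi_\alpha$ and finitely many points of $\Hh$. Then $\min_\alpha\dist(a,\ell_\alpha)\le Ce^{-\vrh(a)/\nu}$ for $a\in K\cap\Hh$.
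\item[(b)] Suppose that $\dist(a_1,\ell_\alpha)\le Ce^{-c\vrh_1}$, $\dist(a_2,\ell_\beta)\le Ce^{-c\vrh_2}$, and $d_{12}\ge1$, where $\vrh_i=\vrh(a_i)$. Let $\vsi_{ij}=-1$ if $\alpha=\beta$ and $\vrh_i<\vrh_j$, and $\vsi_{ij}=1$ otherwise. With $G_{\alpha\alpha}:=1$,
\[
d_{12}=\vsi_{12}\vrh_1+\vsi_{21}\vrh_2-\log G_{\alpha\beta}+O(e^{-c\min\vrh_i}),\qquad\bfe_{12}=\vsi_{12}\bfn(a_1)+O(e^{-c\vrh_1}).
\]
\item[(c)] If $a_1$ is as in \textup{(b)} and $\vrh(a_0)\le\vrh_1/4$, then up to errors $O(e^{-c\vrh_1})$,
\[
d_{01}=\vrh_1+B_\alpha(a_0),\qquad\bfe_{01}=\nabla B_\alpha(a_0),\qquad\bfe_{10}=\bfn(a_1).
\]
\end{enumerate}
\end{lemma}

\subsection{Towers and their exponents}
\begin{prop}\label{prop:tower}
There are distinct points $\xi_1,\dots,\xi_m$ with $m\ge1$, and a labeling of the particles as $a_{\alpha j}$, $1\le j\le k_\alpha$, together with $k_0\in\{0,1\}$ further particles $a_0$, such that
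\be\label{tower}
\vrh(a_0)/\tau\to0,\qquad\vrh(a_{\alpha j})/\tau\to y_{\alpha j}>0,\qquad\dist(a_{\alpha j},\ell_\alpha)\le Ce^{-c\tau}.
\ee
Here $k_1\ge\dots\ge k_m$, and $y_{\alpha j}$ is given by \eqref{expo}. If $k_0=0$, then $m\ge2$ and the pattern is admissible.
\end{prop}
\begin{proof}
\textbf{Step 1: Confinement.}
Choose $\tau_l\to\infty$ along which every $a_i$ converges in $\overline\Hh$, and let $K$ be the convex hull of the limits. At least one limit lies on $\Ss^n$, since $d_{ij}\to\infty$. We apply Lemma \ref{lem:hull} to the convex hull of $\ba(\tau_l)$ and let $l\to\infty$. This gives $\dist(a_i(\tau),K\cap\Hh)\le Ce^{-\delta\tau}$ for all $\tau$.

By \eqref{ode}, $\vrh_i:=\vrh(a_i)\le C\tau$. Lemma \ref{lem:ray}(a) now shows that $a_i$ is within $Ce^{-c\vrh_i}$ of one of the rays to the ideal vertices of $K$. At each time we assign such a ray to each particle. Lemma \ref{lem:ray}(b) then applies to every pair.

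\smallskip\noindent\textbf{Step 2: A monotonicity formula.}
Put $q_i=\vrh_i/\tau$, $\bfn_i=\bfn(a_i)$, and $W=\sum_{i<j}f_{ij}$. By Lemma \ref{lem:ray}(b),
\[
\vrh_i\bfn_i\cdot\bfe_{ij}+\vrh_j\bfn_j\cdot\bfe_{ji}=d_{ij}+O(1).
\]
Also $f_{ij}d_{ij}=\tau f_{ij}-f_{ij}\log f_{ij}=\tau f_{ij}+O(1)$. Therefore
\be\label{vir}
\sum_iq_i\bfn_i\cdot F_i=W+O(\tau^{-1}).
\ee
From \eqref{ode} and \eqref{vir} we compute
\[
\Big(\frac{|q|^2}2\Big)'=\frac{W-|q|^2}\tau+O(\tau^{-2}+|r|),\qquad\Big(\frac W\tau\Big)'=\frac{W-|F|^2}\tau+O(\tau^{-2}+|r|).
\]
Adding and using \eqref{vir} again, we obtain
\[
\Big(\frac{|q|^2}2+\frac W\tau\Big)'=-\frac1\tau\sum_i|F_i-q_i\bfn_i|^2+O(\tau^{-2}+|r|).
\]
Consequently,
\be\label{diss}
\int^\infty\sum_i|F_i-q_i\bfn_i|^2\,\frac{d\tau}\tau<\infty.
\ee

\smallskip\noindent\textbf{Step 3: The limit points of $q$.}
Suppose that $q(\tau_l)\to q^*$ with $\tau_l\to\infty$. Since $|q_i'|\le\tau^{-1}(|F_i-q_i\bfn_i|+|r|)$, \eqref{diss} shows that the oscillation of $q$ on $[\tau_l,2\tau_l]$ tends to zero. Moving $\tau_l$ within this interval, we may assume that $F_i-q_i\bfn_i\to0$ for all $i$. After passing to a subsequence, the rays and signs are fixed, and $f_{ij}\to f_{ij}^*\ge0$.

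The limit $d_{ij}^*$ of $d_{ij}/\tau$ is $|q_i^*-q_j^*|$ for particles on the same ray, and $q_i^*+q_j^*$ otherwise. We have $d_{ij}^*\ge1$. Moreover, $f_{ij}^*=0$ unless $d_{ij}^*=1$, in which case we say that $i$ and $j$ \emph{touch}. At most one $q_i^*$ vanishes; let $k_0$ be their number. For the other particles,
\be\label{equil}
0<q_i^*=\sum_{j\ne i}\vsi_{ij}f_{ij}^*.
\ee
So each of them touches some $j$ with $\vsi_{ij}=1$.

Discard the rays that carry no particle with $q_i^*>0$. On a remaining ray $\ell_\alpha$, let $y_\alpha$ be the least positive value of $q_i^*$. The other positive values exceed $1$, so the corresponding particles can only touch their neighbors on $\ell_\alpha$. By \eqref{equil}, the positive values on $\ell_\alpha$ are therefore
\[
y_\alpha,\ y_\alpha+1,\ \dots,\ y_\alpha+k_\alpha-1.
\]

If $k_0=1$, then all $y_\alpha\ge1$. The first particle on $\ell_\alpha$ must then touch the particle with $q^*_i=0$, so $y_\alpha=1$.

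Suppose that $k_0=0$. Then $y_\alpha+y_\beta\ge1$ for $\alpha\ne\beta$, and for each $\alpha$ equality holds for some $\beta$. Hence $m\ge2$. If $y_1=\frac12-\vartheta$ is the least $y_\alpha$, then $0\le\vartheta<\frac12$ and $y_\beta=\frac12+\vartheta$ for all $\beta\ge2$.

Let $f_{\alpha\beta}^*$ be the limiting force between the first particles on $\ell_\alpha$ and $\ell_\beta$. Summing \eqref{equil} along each ray gives
\[
\tfrac12k_1^2-k_1\vartheta=\sum_{\beta\ge2}f_{1\beta}^*,\qquad\tfrac12k_\beta^2+k_\beta\vartheta=\sum_{\gamma\ne\beta}f_{\beta\gamma}^*\quad(\beta\ge2).
\]
If $\vartheta>0$, then $f_{\beta\gamma}^*=0$ for $\beta,\gamma\ge2$. Thus $2k\vartheta=k_1^2-\sum_{\beta\ge2}k_\beta^2$, and in particular $k_1$ is the largest height. If $\vartheta=0$, we order the rays by height, and the same equations give $\Lambda\le0$. In both cases $\vartheta=\Lambda_+/(2k)$. The condition $\vartheta<\frac12$ reads $\Lambda<k$, which is \eqref{adm} for $k_0=0$.

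Only finitely many vectors $q^*$ are thus possible. The limit set of $q$ is connected, so $q$ converges. A particle with $q_i^*>0$ cannot change rays at large times, and \eqref{tower} follows.
\end{proof}

\subsection{The reduced gradient flow}
Set $x_{\alpha j}=\vrh(a_{\alpha j})-y_{\alpha j}\tau$. Let $\bfx=x\in\R^k$ if $k_0=0$, and $\bfx=(x,a_0)\in\R^{k-1}\times\Hh$ if $k_0=1$. We define
\[
\Psi(\bfx):=\sum_{\alpha,j}y_{\alpha j}x_{\alpha j}+\sum_\alpha\sum_{j\ge2}e^{x_{\alpha,j-1}-x_{\alpha j}}+
\begin{cases}
\displaystyle\sum_{\alpha<\beta,\ y_\alpha+y_\beta=1}G_{\alpha\beta}e^{-x_{\alpha1}-x_{\beta1}}&\text{if }k_0=0,\\[12pt]
\displaystyle\sum_\alpha e^{-x_{\alpha1}-B_\alpha(a_0)}&\text{if }k_0=1.
\end{cases}
\]
By \eqref{tower}, the forces between particles that do not touch are $O(e^{-c\tau})$. By Lemma \ref{lem:ray}(b),(c), the remaining $f_{ij}$ equal the exponential terms of $\Psi$, up to factors $1+O(e^{-c\tau})$. These terms are therefore bounded along the trajectory, and
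\be\label{grad}
\bfx'=-\nabla\Psi(\bfx)+\tilde r,\qquad\int_\tau^\infty|\tilde r|\le Ce^{-c\tau}.
\ee
In particular,
\be\label{decr}
\Psi(\bfx)'\le-|\nabla\Psi|^2+C|\tilde r|.
\ee
The derivation of \eqref{grad} uses only \eqref{ode}, the last bound in \eqref{tower}, and the smallness of $|x|/\tau$ and $\vrh(a_0)/\tau$. It applies equally on finite intervals.

With $h_{\alpha j}=x_{\alpha j}-x_{\alpha,j-1}$ for $j\ge2$, the first two sums in $\Psi$ equal
\be\label{split}
\sum_\alpha P_\alpha x_{\alpha1}+\sum_\alpha\sum_{j\ge2}\big(e^{-h_{\alpha j}}+P_{\alpha j}h_{\alpha j}\big).
\ee
In cases (A), (B), and (D), the balance equations thus say that $x=-\log b$, together with $a_0=a_*$ in case (D), is a critical point of $\Psi$.

\begin{prop}[All bubbles concentrate]\label{prop:zero}
Let $k_0=0$. The function $\Psi$ has a unique minimizer in case \textup{(A)} and a line of minimizers in case \textup{(B)}. In case \textup{(C)}, the balance equations have exactly one solution. In all three cases, $x_{\alpha j}+\iota_\alpha\log\tau\to-\log b_{\alpha j}$ for a solution $b$ of the balance equations.
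\end{prop}
\begin{proof}
The function $\Psi$ is convex, and $\Psi(x(\tau))$ has a limit in $[-\infty,\infty)$ by \eqref{decr}. For any fixed $\bar x$,
\[
\tfrac12\big(|x-\bar x|^2\big)'\le\Psi(\bar x)-\Psi(x)+C\tau|\tilde r|.
\]
Since $\tau|\tilde r|$ is integrable, the limit is at most $\Psi(\bar x)$. So $\Psi(x)\to\inf\Psi$.

If $\bar x$ is a minimizer, then $|x-\bar x|'\le|\tilde r|$, so $|x-\bar x|$ converges. When minimizers exist, $x$ is therefore bounded. Any limit point is then a minimizer, and $x$ converges to it.

In case (A), we have $m\ge3$, all first particles touch, and $\Psi$ is strictly convex. Suppose that $v\in\R^m\setminus\{0\}$ satisfies $v_\alpha+v_\beta\ge0$ for all $\alpha\ne\beta$. Then at most one $v_\alpha$ is negative, and the others are at least $|v_\alpha|$. As $P_\alpha=k_\alpha^2/2$ and $\Lambda<0$, we get $\sum P_\alpha v_\alpha>0$. By \eqref{split}, $\Psi$ tends to $+\infty$ along every ray. Hence it has a unique minimizer.

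In cases (B) and (C), $P_1=\sum_{\beta\ge2}P_\beta$. We write $\Psi=\Psi_0+\Psi_1$, where
\[
\Psi_0=\sum_{\beta\ge2}\big(G_{1\beta}e^{-x_{11}-x_{\beta1}}+P_\beta(x_{11}+x_{\beta1})\big)+\sum_\alpha\sum_{j\ge2}\big(e^{-h_{\alpha j}}+P_{\alpha j}h_{\alpha j}\big).
\]
Let $\bfv\in\R^k$ have entries $-1$ on the first tower and $1$ on the others. Then $\Psi_0$ is invariant under translation by multiples of $\bfv$. On $\bfv^\perp$ it is proper and strictly convex, with a minimizer $x_*$. In case (B), $\Psi_1=0$, and the proof is complete.

In case (C), $\Psi_1=\sum_{2\le\beta<\gamma}G_{\beta\gamma}e^{-x_{\beta1}-x_{\gamma1}}$. Write $x=x^\perp+w\bfv$ with $x^\perp\perp\bfv$, so that $\Psi_1(x)=e^{-2w}\Psi_1(x^\perp)$. Since $\inf\Psi=\min\Psi_0$, we have $x^\perp\to x_*$. Moreover,
\[
kw'=2e^{-2w}\Psi_1(x^\perp)+\tilde r\cdot\bfv.
\]
For $\tilde w=w+k^{-1}\int_\tau^\infty\tilde r\cdot\bfv=w+o(1)$, this gives $(e^{2\tilde w})'\to\frac4k\Psi_1(x_*)$. Hence $e^{2w}/\tau\to\frac4k\Psi_1(x_*)$. It follows that $x-\frac12(\log\tau)\bfv$ converges to the unique minimizer of $\Psi_0$ at which $\Psi_1=k/4$. These conditions are the equations (C).
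\end{proof}

\begin{prop}[One bubble does not concentrate]\label{prop:one}
Let $k_0=1$. Then $m\ge2$, the pattern is admissible, and $\bfx$ converges to a critical point of $\Psi$.
\end{prop}
\begin{proof}
With $h_{\alpha1}=x_{\alpha1}+B_\alpha(a_0)$, \eqref{split} gives
\be\label{saddle}
\Psi=\sum_{\alpha,j}\big(e^{-h_{\alpha j}}+P_{\alpha j}h_{\alpha j}\big)-\mcb(a_0).
\ee
Along any sequence with $\nabla\Psi\to0$, we have $e^{-h_{\alpha j}}\to P_{\alpha j}$ and $\nabla\mcb(a_0)\to0$.

\smallskip\noindent\textbf{Step 1: Almost critical points near the boundary.}
Suppose that $a^l\to\xi\in\Ss^n$ and $\nabla\mcb(a^l)\to0$. We claim that $\xi=\xi_\gamma$ for some $\gamma$, and that
\be\label{edge}
P_\gamma=\sum_{\beta\ne\gamma}P_\beta,\qquad(B_\gamma+B_\beta)(a^l)\text{ is bounded for every }\beta\ne\gamma.
\ee
Indeed, $\nabla B_\beta(a^l)-\bfn(a^l)\to0$ whenever $\xi_\beta\ne\xi$. Since all these vectors have length one, we must have $\xi=\xi_\gamma$, $P_\gamma=\sum_{\beta\ne\gamma}P_\beta$, and $\nabla(B_\gamma+B_\beta)(a^l)\to0$.

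In half-space coordinates $(w,\lambda)$ with $\xi_\gamma=\infty$ and $\xi_\beta=0$,
\[
B_\gamma+B_\beta=\nu\log(1+|w|^2/\lambda^2)+\text{const}.
\]
Its gradient has length $2|w|/(|w|^2+\lambda^2)^{1/2}$. Thus $|w|/\lambda\to0$, which proves \eqref{edge}. In particular, $\mcb$ is bounded along every sequence on which $\nabla\mcb\to0$.

\smallskip\noindent\textbf{Step 2: The gradient tends to zero.}
By \eqref{saddle} and \eqref{tower}, $\Psi\ge-C-C\vrh(a_0)=-o(\tau)$. By \eqref{decr}, $\nabla\Psi\to0$ along some sequence of times tending to infinity. Step 1 shows that $\Psi$ is bounded along this sequence. So \eqref{decr} gives $\int^\infty|\nabla\Psi|^2<\infty$.

The Hessian of $\Psi$ is bounded along the trajectory, so $|\nabla\Psi|^2$ is uniformly continuous in $\tau$. Hence $\nabla\Psi\to0$. All $h_{\alpha j}$ therefore converge, and $\nabla\mcb(a_0)\to0$.

\smallskip\noindent\textbf{Step 3: Convergence of $a_0$.}
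Let $S_\gamma=\sum_iB_\gamma(a_i)$, summed over all $k$ particles. By \eqref{tower},
\[
B_\gamma(a_{\gamma j})=-\vrh(a_{\gamma j})+o(1),\qquad B_\gamma(a_{\beta j})=\vrh(a_{\beta j})-\log G_{\beta\gamma}+o(1)\quad(\beta\ne\gamma).
\]
By Step 2, $\vrh(a_{\alpha j})=j\tau-B_\alpha(a_0)+\text{const}+o(1)$. Hence
\be\label{bus}
S_\gamma=\Big(\sum_{\beta\ne\gamma}P_\beta-P_\gamma\Big)\tau+(k_\gamma+1)B_\gamma(a_0)-\sum_{\beta\ne\gamma}k_\beta B_\beta(a_0)+\text{const}+o(1).
\ee
If $a_0$ were unbounded, Step 1 would give a sequence along which $a_0\to\xi_\gamma$ and \eqref{edge} holds. Then $B_\beta(a_0)\to+\infty$ and $B_\gamma(a_0)\to-\infty$, so $S_\gamma\to-\infty$ by \eqref{bus}. This contradicts Lemma \ref{lem:hull}. Thus $a_0$ is bounded, and its limit points are critical points of $\mcb$.

At a critical point, the distinct unit vectors $\nabla B_\alpha$ satisfy $\sum P_\alpha\nabla B_\alpha=0$. So either $m=2$ and $P_1=P_2$, or $m\ge3$ and $P_1<\sum_{\beta\ge2}P_\beta$. Since $P_\alpha=k_\alpha(k_\alpha+1)/2$, this is \eqref{adm}.

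The Hessian of $B_\alpha$ is nonnegative, with kernel $\R\nabla B_\alpha$. If $m\ge3$, then $\mcb$ has positive definite Hessian. Its critical point is unique, and $a_0$ converges to it.

If $m=2$, the critical set is the geodesic joining $\xi_1$ and $\xi_2$, on which $B_1+B_2$ is constant. Then \eqref{bus} becomes $S_1=kB_1(a_0)+\text{const}+o(1)$. The left-hand side is bounded, so it converges by Lemma \ref{lem:hull}. Hence $a_0$ converges. In both cases $x$ converges as well, because the $h_{\alpha j}$ do.
\end{proof}

\subsection{Completion of the proof of part (2)}
By Propositions \ref{prop:tower}--\ref{prop:one}, the hyperbolic distance from $a_{\alpha j}(t)$ to the parameter of $U_{\lambda_{\alpha j}(t),\xi_\alpha}$ tends to zero. If $k_0=1$, then $a_0\to a_*$. Since $|\log(U_a/U_b)|\le d(a,b)$, Lemmas \ref{lem:pt} and \ref{lem:res} give \eqref{asy}. \qed

\section{Proof of Theorem \ref{thm:an}: Realization}\label{sec:real}
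\subsection{The balance equations}
Fix an admissible pattern. For $k_0=0$, the solutions of the balance equations are counted in Proposition \ref{prop:zero}.

Let $k_0=1$ and $m\ge3$. The convex function $\mcb$ has asymptotic slope at least $\sum_{\beta\ge2}P_\beta-P_1>0$ along every geodesic ray. So it has a unique critical point. By \eqref{saddle}, the corresponding critical point of $\Psi$ is nondegenerate.

Let $k_0=1$ and $m=2$. The solutions are then parametrized by the points $a_*$ of the geodesic from $\xi_1$ to $\xi_2$. This case is realized by the towers of \cite{DDS}, and it also follows from parts (1) and (2). Take $X$ with all $a_i$ on this geodesic. By uniqueness, $u_X$ is invariant under the isometries fixing the geodesic pointwise. Its concentration points are therefore $\xi_1$ and $\xi_2$. By \eqref{adm}, the two heights are equal, and $k_0=1$ since $k$ is odd. A translation along the geodesic moves $a_*$ to any prescribed position.

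\subsection{The shooting argument}
We now treat the remaining cases. Fix a solution of the balance equations. In cases (A), (B), and (D), let $\bar\bfx$ be the corresponding critical point of $\Psi$.

In case (C), let $\bar\bfx(\tau)$ be any forward solution of $\bar\bfx'=-\nabla\Psi(\bar\bfx)$. The function $\Psi_0$ is bounded below and $\Psi_1>0$, so the exponential terms of $\Psi$ are bounded along $\bar\bfx$. The proof of Proposition \ref{prop:zero} gives $\bar\bfx=O(\log\tau)$.

\smallskip\noindent\textbf{Step 1: Coordinates.}
A point $a_{\alpha j}$ near $\ell_\alpha$ is described by $x_{\alpha j}$ and
\[
Y_{\alpha j}:=e^{\vrh(a_{\alpha j})/\nu}\exp_{\xi_\alpha}^{-1}\big(a_{\alpha j}/|a_{\alpha j}|\big)\in T_{\xi_\alpha}\Ss^n.
\]
If $|Y_{\alpha j}|\le1$ and $\vrh(a_{\alpha j})$ is large, then $|Y_{\alpha j}|$ is comparable to $\dist(a_{\alpha j},\ell_\alpha)$. For $a_0$ we use normal coordinates at $a_*$.

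We split $\Xi:=\bfx-\bar\bfx$ orthogonally as $\Xi^++\Xi^-$. In cases (A) and (C), $\Xi^+=0$. In case (B), $\Xi^+$ is the component along $\bfv$. In case (D), it is the component in the negative spectral subspace of $\nabla^2\Psi(\bar\bfx)$.

We consider the tube $\{|Y|<1,\ |\Xi|<\vep_0\}$ for $\tau\ge\tau_0$, where $\vep_0$ is small and then $\tau_0$ is large. In the tube, $d_{ij}\ge\tau-C$.

At time $\tau_0$, we take $\theta=0$, $\Xi^-=0$, and any $(Y,\Xi^+)$ in the tube. Part (1), after a time translation, gives a solution for $\tau\ge\tau_0$ that depends continuously on these data. It satisfies \eqref{ode} with constants independent of $\tau_0$ and of the data.

\smallskip\noindent\textbf{Step 2: An a priori estimate.}
Suppose that such a trajectory stays in the closed tube on $[\tau_0,\tau_1]$, and that $(Y,\Xi^+)(\tau_1)=0$. We claim that
\be\label{apri}
|Y(\tau)|\le Ce^{-c\tau},\qquad|\Xi(\tau)|\le Ce^{-c\tau_0}\quad\text{on }[\tau_0,\tau_1].
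\ee
Let $K$ be the convex hull of the $\xi_\alpha$ and a fixed finite subset of $\Hh$. We choose this subset so that $K$ contains $0$ and, in case (D), the unit ball about $a_*$. All particles lie in $K$ at time $\tau_1$. Lemmas \ref{lem:hull} and \ref{lem:ray}(a) give the bound for $Y$. Hence \eqref{grad} holds on $[\tau_0,\tau_1]$ with uniform constants.

In cases (A) and (C), convexity gives $|\Xi|'\le|\tilde r|$, and $\Xi(\tau_0)=0$.

In case (B), convexity and invariance along $\bfv$ give $|\Xi^-|'\le|\tilde r|$ and $|(\Xi^+)'|\le|\tilde r|$. We integrate the first from $\tau_0$ and the second from $\tau_1$. In particular, $|\Xi^+(\tau)|\le Ce^{-c\tau}$.

In case (D), $\Xi'=-\nabla^2\Psi(\bar\bfx)\Xi+O(|\Xi|^2+|\tilde r|)$, and the Hessian is invertible. We apply Duhamel's formula to $\Xi^-$ from $\tau_0$ and to $\Xi^+$ from $\tau_1$. This yields
\[
\sup|\Xi|\le C\vep_0\sup|\Xi|+Ce^{-c\tau_0}.
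\]
For small $\vep_0$, \eqref{apri} follows in all cases.

\smallskip\noindent\textbf{Step 3: Choice of the data.}
Consider the map $(\tau_1,(Y,\Xi^+)(\tau_0))\mapsto(Y,\Xi^+)(\tau_1)$. It is defined on the relatively open set where the trajectory stays in the open tube up to time $\tau_1$. It is the identity for $\tau_1=\tau_0$. By \eqref{apri}, its zero set is compact when $\tau_1$ is bounded. By (H), it has a zero for every $\tau_1$.

Letting $\tau_1\to\infty$ along a subsequence, we obtain data whose trajectory satisfies \eqref{apri} for all $\tau\ge\tau_0$. In case (B), also $\Xi^+\to0$. This flow has the prescribed pattern. By Section \ref{sec:asy}, its constants solve the balance equations. These equations, with $\Xi^+\to0$ in case (B), determine the constants uniquely. So they are the prescribed ones. \qed

\section{Proof of Theorem \ref{thm:geo}}\label{sec:geo}
\subsection{The moduli space: proof of \textup{(i)}}
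Let $\Sigma=\{N=\vep/2\}\subset\Conf_k(\Hh)\times\R^k$, with $\vep$ as in Section \ref{sec:par}. We map $([X],t_0)\in(\Sigma/S_k)\times\R$ to the maximal flow extending $u_X(\cdot-t_0)$. This map is continuous by Theorem \ref{thm:an}(1) and continuous dependence for the forward flow.

Let $g\in\mcm_k$. Its function $N$ is positive, tends to zero at $-\infty$, and satisfies $\dot N\ge cN^2$. While $N\le\vep/2$, the solution stays in $\mcu_{C\sqrt\vep}$ and does not break down. So $N$ reaches $\vep/2$ at a first time $t_0$. By uniqueness, our map is bijective.

Suppose that $g_l\to g$ in $\mcm_k$, with corresponding data $([X_l],t_l)$ and $([X],t_0)$. When $N=\vep/2$, we have $c\vep^2\le\dot N\le C\mcd$. By \eqref{energy}, there is $c_\vep>0$ such that $J_l(t_l)\le k/n-c_\vep$ for all $l$.

Choose $t_*<t_0$ with $J(t_*)>k/n-c_\vep$. Since $J_l$ is nonincreasing, $t_l>t_*$ for large $l$. The parameters at time $t_*$ converge. The inequality $\dot N\ge cN^2$ then bounds $t_l$ from above, and $|\dot X|\le C$ keeps $[X_l]$ in a compact set. By continuity and injectivity, every limit point of $([X_l],t_l)$ is $([X],t_0)$. Hence $\mcm_k\cong(\Sigma/S_k)\times\R$.

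Finally, the vector field $(V\nabla V/|\nabla V|^2,\theta/2)$ on $\Conf_k(\Hh)\times\R^k$ is $S_k$-equivariant, and the derivative of $N$ along it is $N$. It is complete, because its first component is bounded and $V$ is infinite on the diagonals. Its flow identifies $\Conf_k(\Hh)\times\R^k$ equivariantly with $\Sigma\times\R$. This proves (i).

\subsection{Backward concentration: proof of \textup{(ii)}--\textup{(iii)}}
As $V\to0$, we have $\sigma^{p+1}-\sum_iU_i^{p+1}\to0$ in $L^1$. Also $U_{\lambda,\xi}^{p+1}\omega\rightharpoonup\delta_\xi$ as $\lambda\to0$. Thus \eqref{asy} gives (ii), with $g_*=U_{a_*}^{p-1}g_{\Ss^n}$. Theorem \ref{thm:an}(3) gives (iii).

\subsection{Symmetry: proof of \textup{(iv)}}
Consider a hyperplane of $\Hh$ that has all $\xi_\alpha$, and $a_*$ if $k_0=1$, strictly on one side. Let $\Omega\subset\Ss^n$ be the cap on that side, and let $u^*$ be the reflected solution. We claim that $u^*\le u$ on $\Omega$.

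After a M\"obius transformation, $\Omega=\{z_{n+1}>0\}$, and $a_*$ lies on the positive $z_{n+1}$-axis. Then $U_{a_*}<1$ on the closed lower hemisphere. By \eqref{asy}, $u^*\le1-c$ on $\Omega$ for all sufficiently negative $t$.

Put $w=(u^*-u)_+$, $f=((u^*)^p-u^p)_+$, and $I(t)=\int_\Omega fz_{n+1}$. Both $w$ and $z_{n+1}$ vanish on $\pp\Omega$, and $Lz_{n+1}=pz_{n+1}$. Kato's inequality therefore gives
\[
\dot I\le\int_\Omega(f-pw)z_{n+1}\le I.
\]
For very negative $t$, we have $f\le p(u^*)^{p-1}w\le(1-c)pw$, so that $\dot I\le-cI$. Since $I$ is bounded there, it vanishes for such $t$. By $\dot I\le I$, it vanishes afterwards too. This proves the claim.

Now let a hyperplane contain all $\xi_\alpha$ in its closure. Its reflection preserves $\mcb$. If $k_0=1$, the hyperplane contains $a_*$, by uniqueness when $m\ge3$ and because $a_*$ lies on the geodesic joining the two points when $m=2$. We translate the hyperplane slightly to either side in the Klein model and apply the claim. In the limit, $u^*=u$. By forward uniqueness, the symmetry holds throughout the lifetime of $g$.

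If $m=2$, we move $\xi_1$ and $\xi_2$ to antipodal points. The reflections just obtained then generate $O(n)$. Conversely, as observed in \cite{CKM1}, a finite set invariant under this group has at most two points.

\subsection{The backward Gromov--Hausdorff limit: proof of \textup{(v)}}
The metric in question is $u^{2/\nu}g_{\Ss^n}$, and $U_{\lambda,\xi}^{1/\nu}$ is comparable to $\lambda/(\lambda^2+|z-\xi|^2)$. Fix a large $R$, and consider the sets
\[
A_{\alpha j}=\{\lambda_{\alpha j}/R\le|z-\xi_\alpha|\le R\lambda_{\alpha j}\},
\]
together with $A_0=\{\min_\alpha|z-\xi_\alpha|\ge1/R\}$ if $k_0=1$. They are disjoint for very negative $t$. On each of them, \eqref{asy} shows that $u$ equals $1+o(1)$ times the corresponding bubble. So each is $(1+o(1))$-bi-Lipschitz to a unit sphere with caps of radius $O(1/R)$ removed. The caps surround the two poles for $A_{\alpha j}$, and the points $\xi_\alpha$ for $A_0$.

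The complement of these sets consists of annuli and balls about the $\xi_\alpha$, and one common exterior region if $k_0=0$. In an annulus between $A_{\alpha j}$ and $A_{\alpha,j+1}$,
\[
u^{1/\nu}\le C\big(\lambda_{\alpha j}^{-1}+\lambda_{\alpha,j+1}|z-\xi_\alpha|^{-2}\big).
\]
The same bound holds in the innermost ball with the second term omitted, and in the annulus next to $A_0$ with $\lambda_{\alpha0}:=1$. In the exterior region, $u^{1/\nu}\le C\sum_\alpha\lambda_{\alpha1}|z-\xi_\alpha|^{-2}$.

We integrate these bounds along radial arcs, along spheres centered at the $\xi_\alpha$, and along curves away from these points. Each complementary component then has intrinsic diameter $O(1/R)+o(1)$. These components adjoin the sets $A_{\alpha j}$ and $A_0$ as prescribed in (v). Collapsing each to a point thus gives a Gromov--Hausdorff approximation with error $O(1/R)+o(1)$. We let $t\to-\infty$ and then $R\to\infty$. \qed

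\appendix
\section{Technical Arguments}\label{app}
\subsection{Proof of Lemma \ref{lem:int}}
We have $-\nabla_iV=\sum_jw_{ij}\bfe_{ij}$, where $w_{ij}=e^{d_{ij}}(e^{d_{ij}}-1)^{-2}\ge(e^{d_{ij}}-1)^{-1}$. Let $\Phi$ be the distance to a point of the open segment from $a_1$ to $a_2$ that is not one of the $a_i$. By convexity, every pair contributes a nonnegative amount to $-\sum_i\nabla\Phi(a_i)\cdot\nabla_iV$. The pair $\{1,2\}$ contributes $2w_{12}$. The same holds for any pair, so $|\nabla V|\ge cV$. The upper bound for $V\le1$ is immediate.

For $0<\beta<\frac{p+1}2=\frac n{2\nu}$, we have
\be\label{basic}
\int U_a^{p+1-\beta}U_b^\beta\le Ce^{-\beta d(a,b)}.
\ee
To see this, take $a=0$ and use $U_b\le Ce^{-d(0,b)}|z-b|^{-2\nu}$.

Let $M_1\ge M_2$ be the two largest of the numbers $U_j(z)$. Then
\[
\mce\le CM_1^{p-1}M_2\le CM_1^{p-\frac{1+\delta}2}M_2^{\frac{1+\delta}2}.
\]
Distinguishing whether or not $U_i=M_1$, we also find
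\[
\big|\mce-pU_i^{p-1}(\sigma-U_i)\big|U_i\le C(M_1^{p-1}M_2^2+M_1M_2^p)\le CM_1^{p-\delta}M_2^{1+\delta}.
\]
Since $1+\delta<\frac{p+1}2<p$, \eqref{basic} gives \eqref{int1}. In the same way, $|\sigma^{p-1}-\sum U_i^{p-1}|_{n/2}\to0$ as $V\to0$.

Next, $\la U_a,U_b\ra=\varphi(d(a,b))$, where
\[
\varphi(d)=(1-r^2)^\nu\int|z-r\xi|^{2-n}\,d\omega(z),\qquad r=\tanh\frac d{2\nu}.
\]
The integral is Lipschitz in $r\in[0,1]$, since $\int|z-r\xi|^{1-n}d\omega$ is bounded. Hence both $\varphi$ and $-\varphi'$ equal $c_ne^{-d}(1+O(e^{-d/\nu}))$. This gives \eqref{int2}.

Finally, let $V(\ba^l)\to0$, $\chi_l\perp T_{\ba^l}$, and $\|\chi_l\|=1$. Let $\Phi_i^l$ be a M\"obius action taking the $i$-th bubble to $1$. Along a subsequence, $\Phi_i^l\chi_l\rightharpoonup\chi^i$ in $H$. The limit $\chi^i$ is orthogonal to the spherical harmonics of degree at most one, and the next eigenvalue of $L$ is $p(n+4)/n$. By Rellich's theorem,
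\[
p\int U_i^{p-1}\chi_l^2\to p\int(\chi^i)^2\le\tfrac n{n+4}\|\chi^i\|^2.
\]
The functions $(\Phi_i^l)^{-1}\chi^i$ are asymptotically orthogonal because $d_{ij}\to\infty$. Bessel's inequality gives $\sum\|\chi^i\|^2\le1$, and \eqref{gap} follows. \qed

\subsection{Proof of Lemma \ref{lem:par}}
If $V(\ba)+\|u-\sigma_{\ba}\|<\eta$, then $\psi-\sigma_{\ba}=L^{-1}(u^p-\sigma^p+\mce)$ is $o(1)$ in $H$. The map $X\mapsto\sum(1+\theta_i)U_i$ has bounded derivatives of all orders. Its differential has range $T_{\ba}$, and a uniformly invertible Gram matrix when $V$ and $\theta$ are small. The implicit function theorem gives the decomposition, its smoothness, and the stated bound. It also gives uniqueness in a ball of radius independent of $\ba$.

If $\tilde\ba$ comes from another such decomposition, then $\sum_j\varphi(d(a_i,\tilde a_j))$ is close to $1$ for each $i$. All terms but one are small, and $\varphi(d)$ is close to $1$ only for small $d$. So $\tilde\ba$ is close to a permutation of $\ba$, and local uniqueness applies. \qed

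\subsection{Proof of Lemma \ref{lem:pt}}
Freeze $\sigma=\sigma_{\ba(t_0)}$. Since $|\dot\ba|=o(1)$, we have $|u(t)-\sigma|_{p+1}=o(1)$ on $[t_0-1,t_0]$. Fix $\vep\in(0,\frac12)$ and a sign, and set
\[
m_j=1\pm\vep(1-2^{-j}),\qquad w_j=\big(\pm(u-m_j\sigma)\big)_+,\qquad I_j=[t_0-\tfrac12-2^{-j-1},t_0].
\]
Let $E_j=\int_{m_j\sigma}^upr^{p-1}(r-m_j\sigma)\,dr$ where $w_j>0$, and $E_j=0$ elsewhere. Then $\pp_tE_j=\pm w_j\pp_tu^p$ and
\[
cw_j^{p+1}\le E_j\le C(u+\sigma)^{p+1}\mathbf 1_{\{w_j>0\}}.
\]
For $j\ge1$, we have $w_{j-1}\ge\vep2^{-j}\sigma$ on $\{w_j>0\}$. Hence $u+\sigma\le C_\vep2^jw_{j-1}$ there. Using \eqref{pb} and $0\le L\sigma\le\sigma^p$, we get
\[
\frac d{dt}\int E_j+\|w_j\|^2=\pm\int w_j(u^p-m_jL\sigma)\le C_\vep^j\int w_{j-1}^{p+1}.
\]
Put $Y_j=\int_{I_j}|w_j|_{p+1}^{p+1}\,dt$. A cutoff in time and the Sobolev inequality give
\[
\sup_{I_j}|w_j|_{p+1}^{p+1}+\int_{I_j}|w_j|_{p+1}^2\,dt\le C_\vep^jY_{j-1}.
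\]
Since $\frac{p-1}{p+1}=\frac2n$, it follows that $Y_j\le(C_\vep^jY_{j-1})^{1+2/n}$. As $Y_0=o(1)$, we have $Y_j\to0$ once $\eta$ is small in terms of $\vep$. Using both signs, we obtain $|u/\sigma-1|\le\vep$ at $t_0$. \qed

\subsection{Proof of Lemma \ref{lem:ray}}
(a) The hull $K$ meets $\Ss^n$ only at the $\xi_\alpha$. So a point $a\in K$ with large $\vrh(a)$ is close to some $\xi_\alpha$ in $\overline\Hh$. In a half-space model with $\xi_\alpha=\infty$, both $K$ and $\ell_\alpha$ lie above a bounded set. The height of $a$ is comparable to $e^{\vrh(a)/\nu}$, which gives the bound.

(b) We may assume $c\le1/\nu$. Let $\Theta$ and $\Theta_1$ be the angles of the triangle $(0,a_1,a_2)$ at $0$ and $a_1$. The laws of cosines and sines read
\begin{gather*}
\cosh\frac{d_{12}}\nu=\cosh\frac{\vrh_1-\vrh_2}\nu+2\sinh\frac{\vrh_1}\nu\sinh\frac{\vrh_2}\nu\sin^2\frac\Theta2,\\
\sin\Theta_1=\sin\Theta\,\frac{\sinh(\vrh_2/\nu)}{\sinh(d_{12}/\nu)}.
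\end{gather*}
If $\alpha\ne\beta$, then $\sin(\Theta/2)=|\xi_\alpha-\xi_\beta|/2+O(e^{-\min\vrh_i/\nu})$. This gives the formula for $d_{12}$, and then $\sin\Theta_1\le Ce^{-\vrh_1/\nu}$.

If $\alpha=\beta$, the formula for $d_{12}$ follows from the triangle inequality. In this case $\Theta\le Ce^{-(c+1/\nu)\min\vrh_i}$ and $d_{12}\ge|\vrh_1-\vrh_2|$, so $\sin\Theta_1\le Ce^{-c\vrh_1}$.

In both cases, for large $\vrh_1$, the side lengths show that $\Theta_1$ is close to $\pi$ if $\vsi_{12}=-1$ and close to $0$ otherwise. For bounded $\vrh_1$ there is nothing to prove about $\bfe_{12}$.

(c) Up to the stated errors, we may move $a_1$ onto $\ell_\alpha$. The law of cosines then gives
\[
2\cosh(d_{01}/\nu)=e^{(\vrh_1+B_\alpha(a_0))/\nu}+O\big(e^{(\vrh(a_0)-\vrh_1)/\nu}\big),
\]
which proves the first formula. The part of $\ell_\alpha$ beyond $a_1$ is seen from $a_0$ under an angle $O(e^{-c\vrh_1})$, and so is the segment $[0,a_0]$ from $a_1$. This proves the other two. \qed

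\end{document}
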